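\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainresult}{Main Result}
\newtheorem*{perfection}{Perfection theorem}
\newtheorem*{parity}{Parity theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ww}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
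\newcommand{\cnt}[1]{\langle#1\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\gr}{gr}

\title[The Hofer--Zehnder conjecture for autonomous Hamiltonians]{The Hofer--Zehnder conjecture for autonomous Hamiltonians via low energy Floer theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hofer--Zehnder conjecture predicts that a Hamiltonian diffeomorphism with more fixed points than homology requires has infinitely many periodic points. We prove it for the flow of any Morse function on any closed symplectic manifold. In fact, the periods of the closed orbits fill an interval unless the function is perfect.

On a rational symplectic manifold we reach the same conclusion for perfect functions as well, whenever some critical level contains only critical points of odd index. The proofs use only Floer curves whose energy is too small for bubbling.
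\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History}

In 1984 Conley conjectured that a Hamiltonian diffeomorphism of a torus has infinitely many periodic points. Salamon and Zehnder proved this for nondegenerate maps of symplectically aspherical manifolds \cite{SZ}. The nondegeneracy was later removed by Hingston for tori \cite{Hi} and by Ginzburg in the aspherical case \cite{Gi}. It is now known that counterexamples require a sphere on which both $\ww$ and $c_1$ are positive \cite{GGrev}. The simplest counterexample is an irrational rotation of $S^2$.

In 1992 Franks showed that an area preserving map of $S^2$ with three periodic points has infinitely many \cite{Fr}. In 1994 Hofer and Zehnder proposed that this persists in all dimensions: a Hamiltonian diffeomorphism with more fixed points than the Arnold conjecture demands should have infinitely many periodic points \cite[p.~263]{HZ}. For nondegenerate fixed points, the threshold is taken to be the sum of the Betti numbers.

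Shelukhin proved the conjecture for monotone manifolds with semisimple quantum cohomology \cite{Sh}; see also \cite{CGGlook}. This was extended to semipositive manifolds with semisimple quantum cohomology by Atallah and Lou \cite{AL}, and to toric manifolds by Bai and Xu \cite{BX}. Bai, Shelukhin, Wilkins, and Xu have recently obtained several criteria for infinitely many periodic points which are valid on all closed symplectic manifolds \cite{BSWX}. For the conjecture itself, they note that the proof of \cite{Sh} carries over provided that semisimplicity is retained.

A companion question concerns odd cohomology. Ginzburg and G\"urel showed that a generic Hamiltonian diffeomorphism of a weakly monotone manifold with nonzero odd homology has infinitely many periodic points, and suggested that this may be true of every Hamiltonian diffeomorphism of such a manifold \cite{GGgen}.

\subsection{The periods of a Hamiltonian flow}

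Let $(M,\ww)$ be a closed connected symplectic manifold of dimension $2n>0$. Let $H:M\to\R$ be a Morse function, with Hamiltonian flow $\varphi^t$. The \textbf{period set} of $H$ is
\[
\Per(H):=\{t>0 \mid \text{the flow has a nonconstant contractible orbit } \R/t\Z\to M\}.
\]
We write $N$ for the number of critical points of $H$, and $B:=\dim H^*(M;\Q)$. The Morse inequalities give $N\geq B$, and $H$ is \textbf{perfect} if $N=B$. We call $(M,\ww)$ \textbf{rational} if $\ww(\pi_2(M))\subset\R$ is discrete.

The period set can be small. If $H$ is a generic component of the moment map of a torus action with isolated fixed points, then $\Per(H)$ is discrete and $\varphi^t$ has finitely many periodic points for almost all $t$. In these examples every Morse index is even, so that $H$ is perfect.

\subsection{The perfection and parity theorems}

\begin{mainresult}
The Hofer--Zehnder conjecture holds for the flow of every Morse function on every closed symplectic manifold: if $\varphi^1$ has more than $B$ fixed points, then it has infinitely many periodic points.
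\end{mainresult}

There is no hypothesis on the quantum cohomology of $M$, on its first Chern class, or on the nondegeneracy of the iterates of $\varphi^1$. We deduce the result from the first of the following two theorems.

\begin{perfection}
If $\Per(H)$ contains no interval, then $H$ is perfect.
\end{perfection}

\begin{parity}
Suppose that $(M,\ww)$ is rational. If $\Per(H)$ contains no interval, then every critical level of $H$ contains a critical point of even index.
\end{parity}

\begin{corollary}\label{cor:periodic}
Suppose that one of the following holds.
\begin{enumerate}
\item $H$ is not perfect.
\item $(M,\ww)$ is rational, $H$ takes distinct values at its critical points, and some critical point has odd index.
\end{enumerate}
Then $\Per(H)$ contains an interval, and for every $t\neq0$ the map $\varphi^t$ has periodic points of arbitrarily large minimal period.
\end{corollary}

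A critical point of odd index exists whenever $H_{\mathrm{odd}}(M;\Z)\neq0$. Thus case (2) confirms the suggestion of \cite{GGgen} for the flows of Morse functions with distinct critical values on rational manifolds. This covers manifolds which are swept out by holomorphic spheres, such as the cubic threefold.

\begin{remark}
Autonomy is used throughout, and we do not settle either question for time-dependent Hamiltonians. Also, our argument does not exclude a critical point of odd index which lies on the same level as one of even index.
\end{remark}

\subsection{Strategy of the proof}

Suppose that $\Per(H)$ contains no interval. Then for a dense set of times $t$ the Floer complex of $tH$ is generated by the critical points. Following Chekanov \cite{Ch}, we count only curves with energy below the area of a holomorphic sphere. Classical transversality then suffices on every $M$.

\subsubsection*{The differential vanishes at large times}

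Rotation of the loop parameter acts on the Floer cylinders of an autonomous Hamiltonian. This symmetry has a long history; see \cite{FHS, PolSh}. When $\abs{t}$ is large, the rotation invariant cylinders have too much energy to be counted. We show that for a large prime $p$ one can achieve transversality while keeping a free action of $\Z/p$, so the differential vanishes modulo $p$. This is an elementary counterpart of the growth of the shortest bar in \cite{CGGlook}, which was derived from Seidel's equivariant product \cite{Sepants}.

\subsubsection*{The minimum is almost invertible}

For a circle action, an extremum of the moment map gives the leading term of an invertible element of quantum cohomology \cite{Seinv, MT}. We have no circle action, but the linearized flow at a minimum $x$ almost returns to the identity at certain large times $T$. For small $\delta$ we multiply the generators $x$ at the times $T+\delta$ and $-T+\delta$. The constant pair of pants is regular, so the product begins with the unit of Morse cohomology. Constant pairs of pants were used to detect nonzero products by \c{C}ineli, Ginzburg, and G\"urel \cite{CGGcurves}. Here they show that the complex at time $T+\delta$, which has rank $N$ and no differential, almost injects into a module of rank $B$.

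\subsubsection*{Adding punctures and forgetting a marked point}

For a circle action, the eigenvalues of multiplication by the equivariant symplectic class are proportional to the critical values \cite{AB}. In a unital graded ring, an eigenvalue which occurs in odd degree also occurs in even degree. To imitate this argument without a circle action, we deform the product by inserting any number of extra punctures labeled by $x$. This is a deformation by a Maurer--Cartan element, as in \cite{BESmc, PomSe}; the $\Z/p$ symmetry removes all obstructions. An analog of the divisor axiom of \cite{KM} then computes the eigenvalues to first order.

\subsection{Organization of the paper}

In \S~\ref{sec:floer} we set up Floer theory below the bubbling threshold. In \S~\ref{sec:large} we prove that the differential vanishes at large times. In \S~\ref{sec:minimum} we study multiplication by the minimum. In \S~\ref{sec:deform}, which is needed only for the parity theorem, we construct the deformed product. In \S~\ref{sec:proofs} we prove the results stated above.

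\section{Floer theory below the bubbling threshold}\label{sec:floer}

\subsection{Conventions}

The Hamiltonian vector field $X$ is defined by $\ww(\cdot,X)=dH$. We normalize $\min H=0$ and fix a point $x$ with $H(x)=0$. Let $h:=\max H$, and let $g>0$ be the smallest difference between two distinct critical values.

Since the Hessian at $x$ is positive definite, we may identify $T_xM$ symplectically with $\C^n$ in such a way that
\[
d\varphi^t(x)=\operatorname{diag}(e^{2\pi i a_1t},\ldots,e^{2\pi i a_nt}),\qquad a_1,\dots,a_n>0.
\]
Fix a compatible almost complex structure $J_*$ which is standard on $T_xM=\C^n$, and whose metric makes the gradient flow of $H$ Morse--Smale. Fix $E\in(0,\tfrac14)$ such that every nonconstant $J$-holomorphic sphere has area greater than $2E$, for all $J$ near $J_*$.

\begin{definition}
A time $t\neq0$ is \textbf{admissible} if $\abs t\notin\Per(H)$ and $\det(1-d\varphi^t(y))\neq0$ for all $y\in\Crit(H)$.
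\end{definition}

\begin{lemma}\label{lem:admissible}
The set of admissible times is open and contains all sufficiently small $t\neq0$. It is dense if $\Per(H)$ contains no interval.
\end{lemma}
\begin{proof}
The determinants vanish on a closed discrete set of times, and $\inf\Per(H)>0$ by \cite{Yo}. If nonconstant contractible orbits have periods converging to $t>0$, then a subsequence converges to a nonconstant contractible orbit or to a degenerate fixed point of $\varphi^t$. The three assertions follow.
\end{proof}

\subsection{Complexes and operations}\label{subsec:operations}

Let $p$ be a prime. We take coefficients in the ring
\[
\Lambda:=\Big\{\text{finite sums }\sum_i c_iq^{e_i} \Bigm| c_i\in\F_p,\ e_i\in[0,\infty)\Big\}\Big/(q^E).
\]
Every nonzero element of $\Lambda$ is a unit times $q^e$ for some $e<E$.

Let $t$ be admissible and let $J^t=(J^t_\theta)_{\theta\in\R/\Z}$ be a loop of compatible almost complex structures near $J_*$. A \textbf{Floer cylinder} at time $t$ is a solution $u:\R\times\R/\Z\to M$ of
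\begin{equation}\label{eq:floer}
\partial_su+J^t_\theta(u)\big(\partial_\theta u-tX(u)\big)=0
\end{equation}
which converges to critical points at both ends. The input is at $s=+\infty$ and the output is at $s=-\infty$. The complex $C(t)$ is the free $\Lambda$-module on $\Crit(H)$. Its differential counts Floer cylinders of index one modulo translation, with signs and with weight $q^{\text{energy}}$. We denote its cohomology by $V(t)$.

Next let $S=\C\setminus\{z_1,\ldots,z_k\}$ with $k\geq0$. The $z_i$ are inputs and $\infty$ is the output. We use cylindrical ends of the form
\[
(s,\theta)\mapsto z_i+c_ie^{-2\pi(s+\sqrt{-1}\theta)},\qquad c_i>0,
\]
with $s\geq0$ at the inputs. At the output we take $i=0$, $s\leq0$, and any center $z_0$. Assign admissible times $t_0,\ldots,t_k$ to the ends.

\begin{definition}
A \textbf{datum} on $S$ consists of the following.
\begin{itemize}
\item A $1$-form $\beta$ which equals $t_i\,d\theta$ on the $i$th end.
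\item A compactly supported $1$-form $K$ with values in $C^\infty(M)$.
\item A family $(J_z)_{z\in S}$ of compatible almost complex structures which equals $J^{t_i}$ on the $i$th end.
\end{itemize}
A \textbf{solution} is a map $u:S\to M$ with $(du-X\otimes\beta-X_K)^{0,1}=0$ which converges to critical points $y_0,\ldots,y_k$ at the ends. The \textbf{unperturbed equation} is the one with $K=0$ and $J=J_*$.
\end{definition}

Throughout the paper, $K$, $J-J_*$, and $J^t-J_*$ are chosen last, after the times, the prime, and the forms $\beta$. They are as $C^\infty$-small as we wish.

A solution extends to a continuous map from $S^2$, whose symplectic area we write as $\ww(u)$. Its \textbf{topological energy} is
\begin{equation}\label{eq:energy}
\cE(u):=\ww(u)+t_0H(y_0)-\sum_{i\geq1}t_iH(y_i).
\end{equation}
For the unperturbed equation, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
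\tfrac12\int_S\abs{du-X\otimes\beta}^2=\cE(u)+\int_S H(u)\,d\beta.
\end{equation}
We call any number $\kappa>h\int_S\abs{d\beta}$ a \textbf{curvature bound}. For small perturbations, the energy of $u$ is at most $\cE(u)+\kappa$. The energy of a Floer cylinder is exactly $\cE(u)$. A regular datum with a curvature bound defines an operation
\[
C(t_1)\otimes\cdots\otimes C(t_k)\to C(t_0),\qquad y_1\otimes\cdots\otimes y_k\mapsto\sum_{u}\pm\, q^{\cE(u)+\kappa}\,y_0,
\]
where the sum runs over the isolated solutions and the signs come from coherent orientations \cite{FH}.

Only curves of energy less than $E$ contribute, and these cannot bubble. Therefore the proofs for aspherical manifolds \cite{FHS, Sch} apply and give the following.
\begin{itemize}
\item $C(t)$ is a complex, and the operations are chain maps.
\item Up to chain homotopy, an operation depends only on the ends and on $\kappa$. Gluing surfaces corresponds to composing operations and adding curvature bounds.
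\item The Fredholm index of a solution is congruent modulo $2$ to the sum of the Morse indices of $y_0,\dots,y_k$. Indeed, at an admissible time the sign of $\det(1-d\varphi^t(y))$ is the sign of the determinant of the Hessian at $y$.
\end{itemize}

Let $\delta>0$ be a small number, to be fixed in \S~\ref{subsec:constants}. We will use three operations.
\begin{enumerate}
\item The \textbf{product} $V(t)\otimes V(t')\to V(t+t')$ has $k=2$, $d\beta=0$, and $\kappa=\delta$. It is associative.
\item The \textbf{continuation map} $V(t)\to V(t')$ has $k=1$ and $\kappa=h\abs{t-t'}+\delta$. Going from $t$ to $t'$ and back is multiplication by $q^{2\kappa}$.
\item The \textbf{unit} $e_t\in V(t)$ has $k=0$ and $\kappa=h\abs t+\delta$. Multiplication by $e_t$ is $q^\delta$ times a continuation map.
\end{enumerate}
In particular,
\begin{equation}\label{eq:unit}
e_t\cdot v=0\quad\Longrightarrow\quad q^{2h\abs t+3\delta}\,v=0.
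\end{equation}

\subsection{Small times}

\begin{lemma}\label{lem:null}
Fix a compact family of pairs $(S,\beta)$, which may degenerate along necks. If $\ep\neq0$ is sufficiently small, then every solution of the unperturbed equation for $(S,\ep\beta)$ with energy at most $E$ is null-homotopic as a map from $S^2$.
\end{lemma}
\begin{proof}
Consider a sequence of such solutions with $\ep\to0$, and use metrics which are cylindrical on the ends and necks. The gradients are bounded, since there is no bubbling. Every pointed limit is a $J_*$-holomorphic map from a punctured sphere with area at most $E$, and so is constant. Hence the gradients tend to zero uniformly. The thick parts, and the circles in the ends and necks, then have images of small diameter. Contracting them gives a homotopy to a map which factors through a tree.
\end{proof}

Fix an integer $\ell$, and consider the times $t\in\{\delta,2\delta,\ldots,\ell\delta\}$ with $\delta$ small. By Lemma~\ref{lem:null} and compactness, only null-homotopic curves contribute to the complexes and operations at these times. Conversely, null-homotopic solutions have energy $O(\delta)$. So we are counting just as on an aspherical manifold, and two standard facts apply.

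First, with $J^t=J_*$, the complex $C(t)$ is the Morse complex of $H$, in which a gradient line with input $y$ and output $y'$ has weight $q^{t(H(y')-H(y))}$ \cite[Thm.~7.3]{SZ}. Hence the formulas $y\mapsto q^{tH(y)}y$ and $y\mapsto q^{t(h-H(y))}y$ define maps
\begin{equation}\label{eq:iota}
\iota_t:H^*(M;\Lambda)\to V(t),\qquad \pi_t:V(t)\to H^*(M;\Lambda),\qquad \iota_t\pi_t=q^{th}.
\end{equation}
Second, the product and the unit correspond to the cup product and to $1$ \cite{PSS, Sch}. With the weights given by \eqref{eq:energy}, this says that
\begin{equation}\label{eq:cup}
\iota_t(\gamma)\cdot\iota_{t'}(\gamma')=q^\delta\,\iota_{t+t'}(\gamma\smallsmile\gamma'),\qquad e_t=q^{th+\delta}\,\iota_t(1).
\end{equation}

\section{The differential at large times}\label{sec:large}

\begin{proposition}\label{prop:vanishing}
Let $t$ be admissible with $\abs t\,g>E$. For every sufficiently large prime $p$ there exist loops $J^t$, arbitrarily close to $J_*$, such that:
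\begin{enumerate}
\item $J^t_{\theta+1/p}=J^t_\theta$, and $J^t_\theta=J_*$ at the critical points,
\item every Floer cylinder of energy less than $E$ is regular,
\item the differential of $C(t)$ is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a cylinder \emph{symmetric} if $u(s,\theta+1/p)=u(s,\theta)$.

\smallskip
\noindent\textit{Step 1. For $p$ large and $J^t$ near $J_*$, every symmetric Floer cylinder of energy at most $E$ is constant.}
Suppose first that $J^t=J_*$. A symmetric cylinder has the form $u(s,\theta)=u'(ps,p\theta)$, where $u'$ is a Floer cylinder at time $t/p$. For $p$ large, $u'$ is null-homotopic by Lemma~\ref{lem:null}. So $\ww(u)=0$, and the energy of $u$ is $t(H(y_0)-H(y_1))$. This number is either zero or at least $\abs t\,g>E$.

Now fix $p$, and suppose that the claim fails for a sequence of loops converging to $J_*$. Since the critical points are nondegenerate orbits, suitable translates of the cylinders converge to a nonconstant Floer cylinder for $J_*$. The limit is symmetric and has energy at most $E$, which is impossible.

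\smallskip
From now on $J^t$ satisfies (1), and $u$ is a nonconstant Floer cylinder of energy less than $E$. For $0<j<p$, the rotated map $u_j(s,\theta):=u(s,\theta+j/p)$ solves the same equation.

\smallskip
\noindent\textit{Step 2. The map $u_j$ is not a translate of $u$.}
If $u(s,\theta)=u(s+c,\theta+j/p)$, then applying this $p$ times gives $u(s,\theta)=u(s+pc,\theta)$. Since $u$ has finite nonzero energy, $c=0$. As $p$ is prime, $u$ is then symmetric, contrary to Step 1.

\smallskip
\noindent\textit{Step 3. Transversality.}
By \cite[Thm.~4.3]{FHS} there is an open dense set $U$ of points $(s,\theta)$ at which
\[
\partial_su\neq0,\qquad u(s,\theta)\notin\Crit(H),\qquad u(s,\theta)\notin u(\R\setminus\{s\},\theta).
\]
The set $Z_j:=\{(s,\theta)\in U\mid u(s,\theta)\in u_j(\R,\theta)\}$ is closed in $U$. We claim that it has empty interior.

The zeros of $\partial_su_j$ are discrete \cite[Lem.~4.1]{FHS}, and away from them the map $(s,\theta)\mapsto(\theta,u_j(s,\theta))$ is an immersion. If $Z_j$ had an interior point, Baire's theorem would give an open set on which
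\[
u(s,\theta)=u_j(f(s,\theta),\theta)
\]
with $f$ smooth. Substituting this into \eqref{eq:floer} yields
\[
(\partial_sf-1)\,\partial_su_j+(\partial_\theta f)\,J^t_\theta\,\partial_su_j=0.
\]
Thus $f=s+c$ locally. By unique continuation $u$ is a translate of $u_j$, contrary to Step 2.

Consequently $U\setminus\bigcup_jZ_j$ is open and dense. Let $(s,\theta)$ belong to this set. Take a variation of $J^t$ supported near $(\theta,u(s,\theta))$, and extend it to be $1/p$-periodic. The additional $p-1$ copies of the support miss the graph of $u$. So periodic variations have the same effect on the equation for $u$ as the variations used in the proof of \cite[Thm.~5.1]{FHS}. That proof now shows that (2) holds for a generic loop near $J_*$ satisfying (1).

\smallskip
\noindent\textit{Step 4. Counting.}
By Step 2, $\Z/p$ acts freely on the set of Floer cylinders of index one and energy less than $E$, taken modulo translation. It preserves the input, the output, and the energy. It also preserves signs. Indeed, by (1) the asymptotic operators do not depend on $\theta$. Rotating $u$ and its linearized operator through the angles in $[0,1/p]$ therefore gives a path of Fredholm operators with fixed asymptotics, and a coherent orientation is continuous along such a path. Hence every coefficient of the differential is divisible by $p$.
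\end{proof}

\section{Multiplication by the minimum}\label{sec:minimum}

In this section and the next, we assume that $\Per(H)$ contains no interval.

\subsection{The choice of constants}\label{subsec:constants}

We make the following choices, in this order.

\begin{enumerate}
\item Choose an integer $\nu$ with $\nu g>N(h+2)+5$, and put $\ell:=2\nu+N+3$.

\item Below, $O(\delta)$ denotes a quantity bounded by $\delta$ times a constant which depends only on $n$, $h$, and $\ell$. Choose $\delta$ so small that the finitely many such quantities which appear are less than $E$, that \eqref{eq:iota} and \eqref{eq:cup} hold, and that $(\ell+1)\delta a_i<1$ for all $i$.

\item Choose $T>2/g+\ell\delta$, together with integers $m_i$ and $n_c$, such that
\begin{equation}\label{eq:recurrence}
\abs{Ta_i-m_i}<\delta a_i,\qquad \abs{Tc-n_c}<\delta
\end{equation}
for all $i$ and all critical values $c$. We also require that every time in
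\[
\cT:=\{kT+j\delta\mid k,j\in\Z,\ -1\leq k\leq\ell,\ 1\leq j\leq\ell\}
\]
is admissible. This is possible: by Dirichlet's theorem \eqref{eq:recurrence} holds on an unbounded open set of $T$, and by Lemma~\ref{lem:admissible} admissibility is an open and dense condition.

\item Choose a prime $p>\max(\ell,Th+1)$ such that $\dim H^*(M;\F_p)=B$, and such that Proposition~\ref{prop:vanishing} applies to all times in $\cT$ with $k\neq0$.
\end{enumerate}

At the times with $k\neq0$ we use the loops $J^t$ of Proposition~\ref{prop:vanishing}. For these times
\[
V(t)=C(t)\simeq\Lambda^N,
\]
and we write $x_t\in V(t)$ for the class of the minimum $x$. Note that the integers $n_c$ are distinct modulo $p$, and that $n_0=0$.

\subsection{Almost injectivity}

\begin{lemma}\label{lem:constant}
Let $1\leq j<\ell$. The coefficient of $x$ in the cocycle
\[
x_{\mp T+\delta}\cdot x_{\pm T+j\delta}\in C((j+1)\delta)
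\]
is $q^\delta$ times a unit of $\Lambda$.
\end{lemma}
\begin{proof}
Consider first the unperturbed equation, with $x$ at all three ends. Since $\beta$ is closed, \eqref{eq:stokes} shows that $\cE(u)\geq0$, with equality only if $du=X\otimes\beta$. In that case $u$ is the constant map $x$.

We claim that this constant solution is regular; compare \cite{Sepants, CGGcurves}. The linearized equation is the unperturbed equation for the quadratic part of $H$ on $\C^n$. By \eqref{eq:stokes} on $\C^n$, an element of its kernel has zero energy, and hence vanishes. With $t_1=\mp T+\delta$ and $t_2=\pm T+j\delta$, the Fredholm index is
\[
2\sum_{i=1}^n\big(\lfloor t_1a_i\rfloor+\lfloor t_2a_i\rfloor-\lfloor(t_1+t_2)a_i\rfloor\big).
\]
By \eqref{eq:recurrence} and the choice of $\delta$, the three integer parts are $\mp m_i$, $\pm m_i$, and $0$. So the index is zero, which proves the claim.

As the perturbation tends to zero, solutions with $\cE(u)\leq0$ converge to broken solutions of the unperturbed equation with zero energy, that is, to the constant. By the implicit function theorem, for a small perturbation there is exactly one such solution, and it has $\cE(u)=0$. It contributes $\pm q^\delta$. All other solutions contribute higher powers of $q$.
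\end{proof}

\begin{proposition}\label{prop:injective}
Let $t=kT+j'\delta\in\cT$ with $1\leq k<\ell$, and let $j\geq1$ satisfy $j+j'+2\leq\ell$. For either sign, and for every $v\in V(t)$,
\[
x_{\pm T+j\delta}\cdot v=0\quad\Longrightarrow\quad q^{O(\delta)}v=0.
\]
\end{proposition}
\begin{proof}
Put $t':=(j+1)\delta$ and $\xi:=x_{\mp T+\delta}\cdot x_{\pm T+j\delta}\in V(t')$. By associativity, $\xi\cdot v=0$.

Since $M$ is connected, a Morse cocycle of degree zero is a multiple of the sum of the local minima. Hence Lemma~\ref{lem:constant} gives
\[
\pi_{t'}(\xi)=\mu+\eta,\qquad \mu=q^{t'h+\delta}\cdot\text{unit}\in\Lambda,\qquad\eta\in H^{>0}(M;\Lambda).
\]
We have $\eta^{2n+1}=0$. So the class $\gamma:=\sum_{i=0}^{2n}\mu^{2n-i}(-\eta)^i$ satisfies $\gamma\smallsmile\pi_{t'}(\xi)=\mu^{2n+1}$. By \eqref{eq:iota} and \eqref{eq:cup},
\[
q^{t'h}\,\iota_\delta(\gamma)\cdot\xi=\iota_\delta(\gamma)\cdot\iota_{t'}\pi_{t'}(\xi)=q^\delta\mu^{2n+1}\,\iota_{t'+\delta}(1).
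\]
Multiplying by $v$, and using \eqref{eq:cup} again, we obtain $q^{O(\delta)}e_{t'+\delta}\cdot v=0$. The conclusion follows from \eqref{eq:unit}.
\end{proof}

\section{The deformed product}\label{sec:deform}

In this section $(M,\ww)$ is rational. Multiplying $\ww$ and $H$ by the same positive constant does not change the flow. So we may assume, before making any of the preceding choices, that $\ww$ agrees on $\pi_2(M)$ with a class in $H^2(M;\Z)$. Let $Y\subset M\setminus\Crit(H)$ be a closed cooriented submanifold of codimension two which is Poincar\'e dual to this class.

We use only closed forms $\beta$, and only the times $kT+j\delta\in\cT$ with $k\geq1$. All differentials are therefore zero. We set
\[
\tau:=T+\delta,\qquad t_*:=T+\nu\delta.
\]
An input which has time $\tau$ and is labeled by $x$ will be called a \textbf{cap}.

\subsection{Low solutions}

For a solution $u$ with times $t_i=k_iT+j_i\delta$, consider the integer
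\[
e(u):=\ww(u)+k_0\,n_{H(y_0)}-\sum_{i\geq1}k_i\,n_{H(y_i)}.
\]
By \eqref{eq:recurrence} we have $\cE(u)=e(u)+O(\delta)$. Since $\cE(u)\geq-\delta$, it follows that $e(u)\geq0$. We say that $u$ is \textbf{low} if $e(u)=0$. Low solutions have energy $O(\delta)$, and all other solutions have $\cE(u)>E$. The integer $e$ is additive under gluing, so a broken solution is low exactly when its components are low.

We may therefore discard the variable $q$. Let $\overline C(t)$ be the $\F_p$-vector space with basis $\Crit(H)$, graded by the parity of the Morse index. Operations on these spaces will be signed counts of low solutions.

\begin{lemma}\label{lem:bijective}
For $t$ and $j$ as in Proposition~\ref{prop:injective}, multiplication by $x_{T+j\delta}$ is an isomorphism $\overline C(t)\to\overline C(t+T+j\delta)$.
\end{lemma}
\begin{proof}
Let $(c_{y'y})$ be its matrix. By \eqref{eq:energy}, the matrix of the same product over $\Lambda$ has the form $\big(c_{y'y}\,q^{f'(y')-f(y)}\big)$, where $f$ and $f'$ are functions on $\Crit(H)$ of size $O(\delta)$. Adding a constant to both, we may assume $f\geq0$. If $\sum v_yy\neq0$ lies in the kernel over $\F_p$, then $\sum v_yq^{f(y)}y$ lies in the kernel over $\Lambda$ and is not annihilated by $q^{O(\delta)}$. This contradicts Proposition~\ref{prop:injective}.
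\end{proof}

\begin{lemma}\label{lem:triangular}
Let $u$ be a low solution whose inputs are $r$ caps and a point $y$ at time $it_*+r'\tau$, where $i\in\{1,2\}$ and $r+r'\leq N$. Let $y'$ be its output.
\begin{enumerate}
\item We have $H(y')\geq H(y)$.
\item If $H(y')=H(y)=c$, then $\ww(u)=-rn_c$.
\item If $u$ is a nonconstant Floer cylinder, then $H(y')>H(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the time of $y$ as $kT+j\delta$, so that $k+r\leq N+2$ and $j\geq\nu$. From $e(u)=0$ and \eqref{eq:recurrence} we get
\[
-\delta\leq\cE(u)\leq j\delta\,\big(H(y')-H(y)\big)+(2N+4+Nh)\,\delta.
\]
If $H(y')\leq H(y)-g$, this contradicts the choice of $\nu$. Assertion (2) is the equation $e(u)=0$. For a Floer cylinder with $H(y')=H(y)$ it gives $\cE(u)=0$, which proves (3).
\end{proof}

\subsection{Symmetric data on the Fulton--MacPherson spaces}

For $k\geq2$, let $\cF_k$ be the Fulton--MacPherson compactification of the space of $k$ distinct labeled points in $\C$, modulo translations and positive dilations. It is a compact connected manifold with corners, of dimension $2k-3$. Its codimension one faces are products $\cF_{k-i+1}\times\cF_i$, one for each set of $i$ colliding points with $2\leq i<k$. The symmetric group $S_k$ acts freely by relabeling, and the circle acts freely by rotation. For $k<p$ the orders of $S_k$ and $\Z/p$ are coprime, so $S_k\times\Z/p$ acts freely.

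For every tuple of input times whose sum lies in $\cT$, we choose cylindrical ends and a family of data over $\cF_k$ such that:
\begin{itemize}
\item the forms $\beta$ are closed,
\item the choices are consistent with gluing at the boundary strata,
\item the choices are invariant under relabeling and under rotation by $2\pi/p$.
\end{itemize}
Apart from the rotations, this is the usual induction on $k$; see \cite[\S\S~9g,~9i]{Sebook} and \cite{BES, PomSe}. A rotation by $2\pi/p$ shifts $\theta$ by the same amount $\pm1/p$ on every end. This preserves $t\,d\theta$ and $J^t$, and commutes with gluing. So the data given near $\partial\cF_k$ by the inductive hypothesis are invariant. The group acts freely and the spaces of choices are contractible, so the data extend over the quotient of $\cF_k$. For the same reason, invariance does not restrict the variations of $K$ on any one surface, and transversality holds as usual.

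We also allow one of the $k$ points to be a \textbf{marked point} $w$, instead of a puncture. In that case we pull back the data by the map which forgets $w$, and impose the condition $u(w)\in Y$. If only one input remains, the equation is \eqref{eq:floer}. Since $Y$ avoids $\Crit(H)$, a Floer cylinder which carries the marked point is nonconstant.

Let $Q$ be a compact oriented manifold with corners, with a map to $\cF_k$ transverse to the boundary strata. We write $\cnt Q$ for the multilinear map which counts the isolated low solutions over $Q$. For a face lying in $\partial\cF_k$, we count broken solutions. Only finitely many $Q$ will occur. We choose the data, and then $Y$, so that the spaces of low solutions over these $Q$ and their faces are regular.

\begin{lemma}\label{lem:rules}
The following hold over $\F_p$.
\begin{enumerate}
\item The counts over the codimension one faces of $Q$ sum to zero.
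\item The count over a product $Q'\times Q''$ in a face of $\cF_k$ is the composition of $\cnt{Q'}$ and $\cnt{Q''}$, with the Koszul sign.
\item If $Q\subset\cF_k$ is invariant under the circle action, then $\cnt Q=0$. In particular, $\cnt{\cF_k}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Low solutions do not bubble. The ends of a one-dimensional space of low solutions over $Q$ are therefore given by the faces of $Q$ and by the breaking of Floer cylinders. The latter are counted by the differentials, which vanish. This gives (1), and (2) is the consistency of the data. In (3), the group $\Z/p$ acts freely on $Q$, preserving its orientation, and hence acts freely on the solutions. It preserves their signs by the argument in Step 4 of Proposition~\ref{prop:vanishing}.
\end{proof}

\subsection{Inserting caps}

Let $P_r\subset\cF_{r+2}$ be the closure of the set of configurations whose first point is $1$ and whose second point is $0$. We orient it by the complex coordinates of the remaining $r$ points, which will be caps. Let $\sigma$ be a formal variable, and put
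\[
\cV_i:=\bigoplus_{r=0}^N\sigma^r\,\overline C(it_*+r\tau),\qquad i=1,2.
\]
Dropping all terms of order greater than $N$ in $\sigma$, we define
\begin{align*}
v*v'&:=\sum_{r\geq0}\frac{\sigma^r}{r!}\,\cnt{P_r}(v,v',x_\tau,\ldots,x_\tau),\\
Wv&:=\sum_{r\geq0}\frac{\sigma^r}{r!}\,\cnt{P_r}(w,v,x_\tau,\ldots,x_\tau),\\
Lv&:=(\sigma x_\tau)*v.
\end{align*}
In the second line the first point is the marked point. We obtain maps $*:\cV_1\otimes\cV_1\to\cV_2$ and $W,L:\cV_i\to\cV_i$. They preserve parity, since the dimension of $P_r$ and the codimension of $Y$ are even.

\begin{proposition}\label{prop:associative}
We have $WL=LW$. For $v,v'\in\cV_1$ with $v$ even, we have
\[
W(v*v')=(Wv)*v',\qquad L(v*v')=(Lv)*v'.
\]
\end{proposition}
\begin{proof}
Each identity compares two ways of composing three principal entries, namely $(w,x_\tau,v)$, $(w,v,v')$, or $(x_\tau,v,v')$. The two compositions correspond to two points of $\partial\cF_3$. Join these by an embedded arc through the interior, transverse to the boundary. Let $Q_r\subset\cF_{r+3}$ be the preimage of the arc under the map which forgets the last $r$ points, and place caps at those points.

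A codimension one face of $Q_r$ is given by a set $I$ of colliding points. There are three cases.

\smallskip
\noindent\textit{Case 1. $I$ contains at most one principal point.} The configuration of the points of $I$ is unconstrained. So the face has a factor $\cF_{\sharp I}$, and it contributes zero by Lemma~\ref{lem:rules}.

\smallskip
\noindent\textit{Case 2. $I$ contains all three principal points.} The outer configuration is unconstrained, and the face contributes zero for the same reason.

\smallskip
\noindent\textit{Case 3. $I$ contains exactly two principal points.} The face lies over an end of the arc, and is a product $P_{r'}\times P_{r''}$ with $r'+r''=r$. Over each end there are $\binom r{r'}$ such faces. They give equal counts, because the data are invariant under relabeling and $x$ is even.

\smallskip
The spaces $P_r$ have even dimension and at most one entry is odd, so there are no Koszul signs. The two ends of the arc carry opposite orientations. Now apply Lemma~\ref{lem:rules}(1), multiply by $\sigma^r/r!$, and sum over $r$.
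\end{proof}

\subsection{The divisor equation}

Filter $\cV_i$ by the subspaces spanned by the critical points with $H\geq c$. By Lemma~\ref{lem:triangular}(1), $W$ and $L$ preserve this filtration. We denote the graded pieces by $\gr_c\cV_i$, and expand
\[
W=W_0+\sigma W_1+\cdots,\qquad L=\sigma L_0+\sigma^2L_1+\cdots.
\]
Here $L_0$ is the undeformed multiplication by $x_\tau$.

\begin{proposition}\label{prop:divisor}
On $\gr_c\cV_i$ we have $W_0=0$ and $W_1=\epsilon\,n_cL_0$, where the sign $\epsilon=\pm1$ depends only on orientation conventions.
\end{proposition}
\begin{proof}
The map $W_0$ counts nonconstant Floer cylinders, so it vanishes on $\gr_c$ by Lemma~\ref{lem:triangular}(3).

For $W_1$, consider configurations in $\cF_3$ with the input $v$ at $0$, a cap at a point $z$ with $\abs z=1$, and the marked point $w$. We use the closures of three surfaces:
\[
P_1=\{w>0\},\qquad D=\{z=1\},\qquad R=\{w/z<0\}.
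\]
By definition $\cnt{P_1}=W_1$. The surface $R$ is rotation invariant, so $\cnt R=0$. Over $D$ the datum does not depend on $w$. Hence $\cnt D$ counts the solutions $u$ which define $L_0$, each weighted by its intersection number $\ww(u)$ with $Y$. On $\gr_c$ this weight is $-n_c$, by Lemma~\ref{lem:triangular}(2).

We relate the three surfaces by the family
\[
z=e^{-\sqrt{-1}\lambda\psi},\qquad w=\rho\, e^{\sqrt{-1}\psi}z,\qquad(\lambda,\psi,\rho)\in[0,1]\times[-\pi,\pi]\times[0,\infty].
\]
It extends to a map into $\cF_3$ after a real blowup of the segment $\{\psi=0,\rho=1\}$, on which $w=z$. Its faces are as follows.
\begin{itemize}
\item The face $\lambda=1$ is $P_1$, and the face $\lambda=0$ is $D$.
\item The faces $\psi=\pm\pi$ together make up $R$.
\item Over $\rho=0$ and $\rho=\infty$, the marked point lies on a nonconstant Floer cylinder, attached at the input $v$ or at the output. By Lemma~\ref{lem:triangular}(1) and (3), these faces do not contribute on $\gr_c$.
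\item On the exceptional face the map to $\cF_3$ does not depend on $\lambda$, so there are no isolated solutions.
\end{itemize}
Lemma~\ref{lem:rules}(1) now gives $\cnt{P_1}=\pm\cnt D$ on $\gr_c$.
\end{proof}

\section{The perfection and parity theorems}\label{sec:proofs}

We now recall the statements from the introduction and give their proofs.

\begin{perfection}
If $\Per(H)$ contains no interval, then $H$ is perfect.
\end{perfection}
\begin{proof}
Make the choices of \S~\ref{subsec:constants}, and consider the composition
\[
\Lambda^N\simeq V(T+\delta)\xrightarrow{\ x_{-T+\delta}\,\cdot\ }V(2\delta)\xrightarrow{\ \pi_{2\delta}\ }H^*(M;\Lambda)\simeq\Lambda^B.
\]
By Proposition~\ref{prop:injective} and \eqref{eq:iota}, its kernel is annihilated by $q^{O(\delta)}$, which is a nonzero element of $\Lambda$.

Of any two elements of $\Lambda$, one divides the other. So the matrix of this composition can be diagonalized by row and column operations. If $N>B$, the kernel contains a member of a basis of $\Lambda^N$, and no nonzero scalar annihilates such a vector. Hence $N\leq B$.
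\end{proof}

\begin{parity}
Suppose that $(M,\ww)$ is rational. If $\Per(H)$ contains no interval, then every critical level of $H$ contains a critical point of even index.
\end{parity}
\begin{proof}
We regard $\cV_1$ and $\cV_2$ as modules over $A:=\F_p[L]/(L^{N+1})$. The map $L_0$ is an isomorphism by Lemma~\ref{lem:bijective}. It preserves parity and the filtration, so it is an isomorphism on the even and odd part of each graded piece. It follows that each of these parts of $\gr_c\cV_i$ is a free $A$-module, in which the image of $L^r$ consists of the terms of order at least $r$ in $\sigma$.

By Proposition~\ref{prop:associative}, $W$ is $A$-linear. By Proposition~\ref{prop:divisor}, its matrix on each of these free modules satisfies
\begin{equation}\label{eq:eigenvalue}
W\equiv\epsilon\,n_cL\pmod{L^2}.
\end{equation}

Let $N_c$ be the number of critical points of even index on the level $c$, and put $N':=\sum_cN_c\leq N$. The even part of $\cV_1$ is a free $A$-module of rank $N'$. Let $\chi\in A[Z]$ be the characteristic polynomial of $W$ on it. By \eqref{eq:eigenvalue},
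\begin{equation}\label{eq:chi}
\chi(Z)=\prod_c(Z-\epsilon\,n_cL)^{N_c}+\big(\text{terms of total degree}>N'\text{ in }Z,L\big).
\end{equation}
The Cayley--Hamilton theorem gives $\chi(W)\,x_{t_*}=0$. By Proposition~\ref{prop:associative},
\[
\chi(W)\,(x_{t_*}*v)=\big(\chi(W)\,x_{t_*}\big)*v=0\qquad\text{for all }v\in\cV_1.
\]
The map $v\mapsto x_{t_*}*v$ is an isomorphism $\cV_1\to\cV_2$, because its term of order zero in $\sigma$ is one by Lemma~\ref{lem:bijective}. Hence $\chi(W)=0$ on all of $\cV_2$, including its odd part.

Now let $c'$ be any critical value. On the nonzero free module $\gr_{c'}\cV_2$, equations \eqref{eq:eigenvalue} and \eqref{eq:chi} give
\[
0=\chi(W)\equiv\pm\prod_c(n_{c'}-n_c)^{N_c}\cdot L^{N'}\pmod{L^{N'+1}}.
\]
Since $N'\leq N$, the product vanishes in $\F_p$. The integers $n_c$ are distinct modulo $p$, so $N_{c'}>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
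By the perfection theorem in case (1), and by the parity theorem in case (2), $\Per(H)$ contains a compact interval $I$ of positive length. We may assume $t>0$. For each of the infinitely many $\rho\in I\cap t\Q$, choose a nonconstant orbit of period $\rho$. Its points are periodic under $\varphi^t$, with some minimal period $d$.

The minimal period of this orbit under the flow is $\rho/i$ for an integer $i\leq\max I/\inf\Per(H)$. We have $dt=i'\rho/i$ for some positive integer $i'$. For bounded $d$, only finitely many $\rho\in I$ satisfy such an equation. Hence the periods $d$ are unbounded.
\end{proof}

\begin{proof}[Proof of the Main Result]
If $\varphi^1$ fixes a point which is not critical, then it fixes the whole orbit of that point, which is infinite. Otherwise the fixed points are the critical points. Then $N>B$, and Corollary~\ref{cor:periodic} applies.
\end{proof}

\end{document}
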